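\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ddc}{dd^c}
\newcommand{\dbar}{\overline\partial}
\newcommand{\hw}{\widehat\omega}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Vc}{\mathcal{V}}

\title{Simplicity of dynamical degrees and uniqueness of positive
$\ddc$-closed currents for automorphisms of compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be an automorphism of positive entropy of a compact K\"ahler
manifold, with dynamical degrees $d_q$. By a theorem of Dinh and Sibony, a
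$(q,q)$-class involving only eigenvalues of modulus larger than $d_{q-1}$
carries at most one positive closed current. We show that, in the first
degree where $d_q$ is maximal, all these classes together carry exactly one
positive $\ddc$-closed current of mass 1. We also extend their theorem to
$\ddc$-closed currents, with the same bound for $q=1$ and with the bound
$\sqrt{d_{q-1}d_q}$ in the intermediate degrees. Along the way we prove that
$d_q$ is a simple eigenvalue whenever $d_q^2>d_{q-1}d_{q+1}$. Hence an
automorphism with a dominant dynamical degree has a unique measure of
maximal entropy, and this measure is mixing.
\end{abstract}

\noindent
{\bf AMS classification:} 37F80, 32H50, 32U40.

\noindent
{\bf Key-words:} Green current, $\ddc$-closed current, rigid class,
dynamical degree, Monge-Amp\`ere equation.

\tableofcontents

\section{Introduction}

Let $f$ be a holomorphic automorphism of a connected compact K\"ahler
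manifold $(X,\omega)$ of dimension $k$, and let $d_s$ be the spectral radius
of $f^*$ on $H^{s,s}(X,\R)$. These dynamical degrees form a log-concave
sequence. So the {\it multipliers} $\mu_s:=d_s/d_{s-1}$ satisfy
$\mu_1\geq\cdots\geq\mu_k$, and their product is 1. We assume that $f$ has
positive entropy, i.e. $\mu_1>1$, and we denote by $p$ the number of
multipliers larger than 1. Thus $1\leq p\leq k-1$ and
$$1=d_0<\cdots<d_p\geq d_{p+1}\geq\cdots\geq d_k=1.$$

Let $V_q$ be the largest invariant subspace of $H^{q,q}(X,\R)$ on which all
eigenvalues of $f^*$ have modulus larger than $d_{q-1}$. It is non-zero
exactly for $1\leq q\leq p$. Dinh and Sibony proved that a class of $V_q$
contains at most one positive closed current \cite[Theorem 4.3.1]{DS1}.

This leaves two questions. Which classes of $V_q$ do contain a positive
current? Does uniqueness persist among $\ddc$-closed currents, which are the
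ones produced by foliations and by value distribution theory? For surfaces,
the second question was answered in \cite{DS2}, where such classes are called
very rigid. For rigid classes of closed currents on hyperk\"ahler manifolds,
see \cite{SSV}.

For a non-zero weakly positive $\ddc$-closed current $S$, put
$$\lambda(S):=\lim_{n\to\infty}\|f^n_*S\|^{-1/n}.$$
This is the smallest modulus of an eigenvalue of $f^*$ on the invariant
subspace generated by the class of $S$. In bidegree $(q,q)$, that class
belongs to $V_q$ if and only if $\lambda(S)>d_{q-1}$. Our main result is the
following.

\medskip\noindent
{\bf Theorem.} {\it Let $S$ be a non-zero weakly positive $\ddc$-closed
$(q,q)$-current whose class belongs to $V_q$.
\begin{enumerate}
\item $S$ is a limit of smooth weakly positive $\ddc$-closed forms, and
$\lambda(S)=\mu_{i_1}\cdots\mu_{i_q}$ for some $1\leq i_1<\cdots<i_q\leq p$.
\item If $q=1$, or $q=p$, or $\lambda(S)>\sqrt{d_{q-1}d_q}$, then $S$ is
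closed and it is the only weakly positive $\ddc$-closed current in its class.
\item For $q=p$, there is exactly one such current $S$ of mass $1$, the class
being allowed to vary in $V_p$. It satisfies $f^*S=d_pS$.
\end{enumerate}}

The bound $d_{q-1}$ defining $V_q$ is optimal, see Remark \ref{rk_sharp}. By
parts 1 and 2, the theorem of Dinh and Sibony holds for $\ddc$-closed
currents in all degrees when $p\leq 2$, in particular when $k\leq 3$, and also
when $\mu_1=\cdots=\mu_p$. It is natural to expect part 2 with no condition
at all. We have not proved this: the case $1<q<p$ with
$\lambda(S)\leq\sqrt{d_{q-1}d_q}$ remains open.

Part 3 is new even for closed invariant currents. It relies on a spectral gap
of independent interest (Theorem \ref{th_simple}): {\it apart from one copy of
$d_q$, all eigenvalues of $f^*$ on $H^{q,q}(X,\R)$ have modulus at most
$\sqrt{d_{q-1}d_{q+1}}$.} For $q=1$, see Truong \cite{Truong} and Dang-Favre
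\cite{DangFavre}. For general $q$ with $d_q^2>d_{q-1}d_{q+1}$, Hu and Jiang
\cite{HuJiang} recently excluded non-trivial Jordan blocks at the eigenvalues
of modulus $d_q$. This answers the question following
\cite[Proposition 4.4.1]{DS1}, but, as they point out, it does not give
simplicity. Hu \cite{Hu} found the exponent $\sqrt{d_{q-1}d_{q+1}}$ in the
error term for the degrees of $f^n$, by bounding $2\times2$ determinants built
from products of K\"ahler classes. Our estimate is an analogue of his on the
whole group $H^{q,q}(X,\R)$ and comes from a different inequality. It shows
that the hypothesis of {\it simple action on cohomology}, made for example in
\cite{dTD,BD,BBR,LZ}, holds as soon as $d_p>d_{p+1}$.

Section \ref{s_back} collects the tools. Section \ref{s_coh} proves the
spectral gap and computes the growth of nef classes. In Section \ref{s_green}
we prove the main theorem, except for the case $q=1$ of part 2. The case
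$\lambda(S)>\sqrt{d_{q-1}d_q}$ is the easy one: it adapts Cauchy-Schwarz
arguments of the kind used in \cite{DS2,dTD}. Section \ref{s_11} treats $q=1$
by Hodge theory for collapsing K\"ahler metrics.

\medskip\noindent
{\bf Main notations and conventions.} We write $m:=k-q$,
$\ddc=\frac{i}{\pi}\partial\dbar$, $f^{n*}:=(f^n)^*$ and $f^n_*:=(f^n)_*$. As
in \cite{DS1}, {\it positive} means strongly positive. It agrees with the dual
notion of weak positivity in bidegrees $(1,1)$ and $(k-1,k-1)$. The class of
$S$ is $\{S\}$. In intersection numbers, written with dots, a closed form
stands for its class. We put
$\delta_s(n):=f^{n*}\omega^s\cdot\omega^{k-s}$, so that
$\delta_s(n)^{1/n}\to d_s$. The sign $\lesssim$ denotes an inequality up to a
constant factor.

\section{Background on positive $\ddc$-closed currents}\label{s_back}

\subsection{Mass, classes and kernels}

\noindent
$\bullet$ {\bf Mass.} A real $\ddc$-closed $(q,q)$-current $S$ has a class in
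$H^{q,q}(X,\R)$, defined by pairing with closed forms. If $S$ is weakly
positive, its mass $\|S\|=\{S\}\cdot\omega^m$ is comparable to the norm of
$\{S\}$. A positive closed current $\Theta$ of bidimension $(s,s)$ therefore
satisfies $\|f^n_*\Theta\|\lesssim\delta_s(n)\|\Theta\|$.

If $W$ is positive of bidimension $(j,j)$, the Hermitian form
$i^{j^2}\Gamma\wedge\overline{\Gamma'}\wedge W$ on $(j,0)$-forms is
semi-positive and satisfies the Cauchy-Schwarz inequality. To apply this, we
write fixed smooth $(s,s)$-forms as combinations of positive forms, and
$(s+1,s)$-forms as sums of products of positive forms by $(1,0)$-forms.

\medskip\noindent
$\bullet$ {\bf Kernels.} We recall the construction of
\cite[Sections 2.1 and 2.4]{DS1}, which goes back to Gillet and Soul\'e. Let
$\pi:Z\to X\times X$ be the blow-up of the diagonal $\Delta$, $E$ the
exceptional divisor and $\Pi_1,\Pi_2:Z\to X$ the two projections. They are
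submersions, and so are their restrictions to $E$, which coincide. Fix a
K\"ahler form $\hw$ on $Z$ in a class
$C\{\Pi_1^*\omega+\Pi_2^*\omega\}-\{E\}$.

The class of $\Delta$ contains a real form $\alpha_\Delta$ which is a sum of
products of closed forms of pure type coming from the two factors. On $Z$
there are a function $\varphi\leq-2$, a smooth real closed $(1,1)$-form
$\gamma$ and smooth real $(k-1,k-1)$-forms $\eta,\zeta$ such that
$$\ddc\varphi=[E]-\gamma,\qquad d\eta=0,\qquad
\ddc\zeta=\pi^*\alpha_\Delta-\gamma\wedge\eta,$$
and $\eta$ has integral 1 on the fibers of $E\to\Delta$. The formula
$\langle\alpha(\{S\}),\Phi\rangle:=\langle S\otimes\Phi,\alpha_\Delta\rangle$
defines a smooth closed representative $\alpha(c)$ of each class $c$, linear
in $c$.

Choose a smooth convex function $\chi$ with $\chi(s)=0$ for $s\leq-1$ and
$\chi(s)=s$ for $s\geq1$. For $t\geq1$, set
$$\varphi_t:=\chi(\varphi+t)-t,\qquad\gamma_t:=\gamma+\ddc\varphi_t,\qquad
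K_t:=\varphi_t\eta-\zeta.$$
These are smooth on $Z$. We have $-t\leq\varphi_t\leq0$, $\varphi_t=-t$ near
$E$, $|\varphi_{t+1}-\varphi_t|\leq1$ and
$\ddc K_t=\gamma_t\wedge\eta-\pi^*\alpha_\Delta$. Outside
$U_t:=\{\varphi\leq1-t\}$ we have $\varphi_t=\varphi$ and $\gamma_t=0$. Since
$\gamma_t=\chi''d\varphi\wedge d^c\varphi+(1-\chi')\gamma$, there is a constant
$C$ such that $\hw_t:=\gamma_t+C\hw\geq\hw$ for all $t$. The class of $\hw_t$
does not depend on $t$, and $\pm\gamma_t,\pm\ddc\varphi_t\lesssim\hw_t$.

\begin{lemma}\label{l_energy}
Let $W$ be a positive $\ddc$-closed current of bidimension $(1,1)$ on $Z$. If
$h=\varphi_t$ or $h=\varphi_{t+1}-\varphi_t$, then
$\int dh\wedge d^ch\wedge W\lesssim\|h\|_\infty\|W\|$.
\end{lemma}
\proof
Since $\int\ddc(h^2)\wedge W=0$, the integral equals
$-\int h\,\ddc h\wedge W$. We conclude using
$\pm\ddc h\lesssim\hw_t+\hw_{t+1}$.
\endproof

\begin{lemma}\label{l_id}
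For a smooth form $\Phi$ on $X$, put
$\Lc_t\Phi:=\Pi_{1*}(\gamma_t\wedge\eta\wedge\Pi_2^*\Phi)$. Then
$\|\Lc_t\Phi-\Phi\|_\infty\lesssim e^{-t}\|\Phi\|_{C^1}$. The same holds if
$\eta$ is replaced by any closed $(k-1,k-1)$-form with integral $1$ on the
fibers of $E\to\Delta$.
\end{lemma}
\proof
We follow \cite[Lemma 2.4.6]{DS1}. The closed $0$-form
$\Pi_{1*}(\gamma_t\wedge\eta)$ equals 1 for cohomological reasons. So
$\Lc_t\Phi-\Phi$ is the push-forward of
$\gamma_t\wedge\eta\wedge(\Pi_2^*\Phi-\Pi_1^*\Phi)$. Assume
$\|\Phi\|_{C^1}=1$ and let $z$ be a local equation of $E$. The last factor
restricts to 0 on $E$, so it has the form
$O(|z|)+O(1)\wedge dz+O(1)\wedge d\overline z$. Moreover
$\gamma_t=O(e^{2t})dz\wedge d\overline z+O(e^t)$, with support in
$|z|\lesssim e^{-t}$. The product is $O(e^t)$, on a set which meets each fiber
of $\Pi_1$ in volume $O(e^{-2t})$.
\endproof

\subsection{Monge-Amp\`ere equations}

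The next inequality is the reverse Khovanskii-Teissier inequality of Xiao,
Popovici and Lehmann-Xiao \cite{Xiao,Popovici,LX}. We recall their proof,
because we need the exact constant and forms which are not closed.

\begin{proposition}\label{p_rkt}
Let $A$ be a smooth weakly positive $(q,q)$-form and $B$ a smooth positive
$(m,m)$-form with $A\wedge B>0$ everywhere. Every K\"ahler class $b$ contains a
K\"ahler form $\theta$ such that
$$b^k\int A\wedge B\leq\binom kq\int A\wedge\theta^m\int\theta^q\wedge B.$$
\end{proposition}
\proof
By Yau's theorem \cite{Yau}, we can choose $\theta$ with
$\theta^k=\kappa A\wedge B$, where $\kappa=b^k/\int A\wedge B$. At each point,
$$\theta^k\,(A\wedge B)\leq\binom kq(A\wedge\theta^m)(\theta^q\wedge B).$$
Indeed, by linearity we may assume that
$B=\bigwedge_{j\leq m}i\xi_j\wedge\overline\xi_j$ in a $\theta$-orthonormal
coframe. The inequality then says that one diagonal coefficient of $A$ is at
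most the sum of all of them, and these coefficients are non-negative. Take
square roots, integrate and apply the Cauchy-Schwarz inequality.
\endproof

Call a class {\it nef} if it is a limit of classes of smooth weakly positive
$\ddc$-closed forms. In bidegree $(1,1)$ these are the limits of K\"ahler
classes, by the Demailly-P\u{a}un criterion: a class is such a limit if it is
non-negative on $[Y]\wedge\theta^{\dim Y-1}$ for all subvarieties $Y$ and
K\"ahler forms $\theta$ \cite{DP}. Passing to the limit in Proposition
\ref{p_rkt}, we get
\begin{equation}\label{e_rkt}
b^k\,(c\cdot B)\leq\binom kq(c\cdot b^m)(b^q\cdot B)
\end{equation}
for $c$ a nef $(q,q)$-class, $b$ a K\"ahler class and $B$ a smooth positive
closed $(m,m)$-form.

We will also use Ko{\l}odziej's estimate in the following uniform form. It is
the case of density 1 of \cite[Theorem A]{DGG}.

\begin{theorem}\label{th_dgg}
Let $\theta$ be a K\"ahler form and $\rho$ a smooth volume form of mass $1$.
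Assume that $\int e^{-\kappa\psi}\rho\leq A$ for all $\theta$-p.s.h. functions
$\psi$ with $\sup\psi=0$, where $\kappa>0$. Then the $\theta$-p.s.h. solution
of $(\theta+\ddc u)^k=(\int\theta^k)\rho$ has oscillation bounded in terms of
$k,\kappa,A$ only.
\end{theorem}

\section{Action on cohomology groups}\label{s_coh}

\subsection{Simplicity of dynamical degrees}

\begin{theorem}\label{th_simple}
Let $f$ be a surjective holomorphic self-map of $X$ and $1\leq q\leq k-1$.
List the eigenvalues of $f^*$ on $H^{q,q}(X,\R)$ with algebraic multiplicities
and remove one copy of $d_q$. The remaining ones have modulus at most
$\sqrt{d_{q-1}d_{q+1}}$.
\end{theorem}
\proof
Fix $n$. Write $g:=f^n$, $\delta_s:=\delta_s(n)$,
$t:=\sqrt{\delta_{q-1}/\delta_{q+1}}$ and
$\epsilon:=\sqrt{\delta_{q-1}\delta_{q+1}}/\delta_q$. The sequence
$(\delta_s)$ is log-concave by the Khovanskii-Teissier inequality. Hence
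$\epsilon\leq1$ and $t^j\delta_{q+j}\leq\epsilon^{|j|}\delta_q$ for
$-q\leq j\leq m$.

Let $A,B$ be smooth closed forms with $0\leq A\leq\omega^q$ and
$0\leq B\leq\omega^m$, and put $L(A,B):=g^*A\cdot B\in[0,\delta_q]$. For the
K\"ahler class $b:=\{\omega+tg^*\omega\}$, the binomial formula gives
$b^k\geq\binom kqt^q\delta_q$ and
$$g^*A\cdot b^m\leq L(A,\omega^m)+2^k\epsilon\delta_q,\qquad
b^q\cdot B\leq t^q\big(L(\omega^q,B)+2^k\epsilon\delta_q\big).$$
Apply (\ref{e_rkt}) to $c=\{g^*A\}$. The factors $\binom kqt^q$ cancel and we
obtain
$$D(A,B):=L(A,B)-\delta_q^{-1}L(A,\omega^m)L(\omega^q,B)
\leq C_k\epsilon\delta_q.$$
Now $\omega^q-A$ satisfies the same hypothesis as $A$, and
$D(\omega^q-A,B)=-D(A,B)$. So $|D(A,B)|\leq C_k\epsilon\delta_q$.

The forms $A$ and $B$ above span $H^{q,q}(X,\R)$ and $H^{m,m}(X,\R)$.
Therefore $f^{n*}$ is the sum of an operator of rank one and norm
$O(\delta_q)$, and of an operator of norm $O(\epsilon\delta_q)$, uniformly in
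$n$. It follows that
$$\|\wedge^2f^{n*}\|\lesssim\delta_q(n)\sqrt{\delta_{q-1}(n)\delta_{q+1}(n)}.$$
So the product of any two eigenvalues in the list has modulus at most
$d_q\sqrt{d_{q-1}d_{q+1}}$. By the Perron-Frobenius theorem, $d_q$ is in the
list. The result follows.
\endproof

The bound is attained on tori. If $z_1,\ldots,z_k$ are the eigenvalues on
$H^{1,0}$, ordered by decreasing modulus, consider the eigenvalue
$|z_1\cdots z_{q-1}|^2z_q\overline z_{q+1}$.

\subsection{Growth of nef classes}\label{s_growth}

From now on $f$ is an automorphism. For $(1,1)$-classes, write $a\leq a'$ when
$a'-a$ is nef. Let $h$ be a nef $(1,1)$-class such that
$C^{-1}h\leq f^*h\leq Ch$ for some $C$, and put $h_n:=f^{n*}h$ for
$n\in\mathbb{Z}$. Let $\Lambda(h)$ be the set of numbers $\log|z|$, where $z$
is an eigenvalue of $f^*$ on the span of the $h_n$.

\begin{lemma}\label{l_trop}
Let $c$ be a nef $(q,q)$-class, $0\leq q<k$, with $c\cdot h^m>0$. There is a
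non-empty set $\Pc(c,h)\subset\Lambda(h)^m$, invariant under permutations,
such that for $n\in\mathbb{Z}^m$
$$\log(c\cdot h_{n_1}\cdots h_{n_m})=
\max_{\sigma\in\Pc(c,h)}\sum_i\sigma_in_i+O(\log(2+|n|)).$$
\end{lemma}
\proof
The intersection number $e(n)$ on the left is positive. It is a finite sum of
terms $P_z(n)z_1^{n_1}\cdots z_m^{n_m}$, with distinct $z$ and non-zero
polynomials $P_z$. Take for $\Pc(c,h)$ the set of the vectors $(\log|z_i|)_i$.
The upper bound is clear. Each function $z_1^{n_1}\cdots z_m^{n_m}$ which
occurs is a linear combination of translates of $e$. By the hypothesis on $h$,
each translate of $e$ is $\lesssim e$. This gives the lower bound.
\endproof

Let $\psi(s):=e^{\epsilon s}$ with $\epsilon>0$ small. The sums
$\sum\psi(\sigma_i)$ are analytic in $\epsilon$ and determine $\sigma$ up to
permutation. So their maximum on $\Pc(c,h)$ is attained at an element
$\tau(c,h)$ which is unique up to permutation and does not depend on the small
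number $\epsilon$. This element also maximizes $\sum\sigma_i$.

Let $\psi_u$ be the affine function tangent to $\psi$ at $u$. We have
$\psi_u\leq\psi$, with equality only at $u$. For a large integer $N$, define
$$h(u,N):=e^{N\psi_u(0)}h_{\lfloor N\psi'(u)\rfloor}\qquad\mbox{and}\qquad
h(N):=\sum_{u\in\Lambda(h)}h(u,N).$$
For integers $|j_i|\leq N$, Lemma \ref{l_trop} gives
\begin{equation}\label{e_trop}
\log\Big(c\cdot\prod_{i=1}^mf^{j_i*}h(u_i,N)\Big)=
\max_{\sigma\in\Pc(c,h)}\sum_i\big(N\psi_{u_i}(\sigma_i)+j_i\sigma_i\big)
+O(\log N).
\end{equation}

The following result is in the spirit of Xie's formula for mixed degrees
\cite{Xie} and of the theorem of Song-Xie-Yang on arithmetic degrees
\cite{SXY}.

\begin{theorem}\label{th_nef}
Let $c$ be a non-zero nef $(q,q)$-class with $1\leq q\leq k-1$. Then
$(c\cdot f^{n*}\omega^m)^{-1/n}$ converges to $\mu_{i_1}\cdots\mu_{i_q}$ for
some $i_1<\cdots<i_q$.
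\end{theorem}
\proof
Take $h=\{\omega\}$, $\tau:=\tau(c,h)\in\R^m$ and $\ell:=\tau(1,h)\in\R^k$.
Apply (\ref{e_rkt}) to $b=h(N)$ and to a product $B$ of K\"ahler forms in the
classes $h(\tau_i,N)$. By (\ref{e_trop}), the logarithms of $c\cdot B$ and of
$c\cdot b^m$ are both $N\sum\psi(\tau_i)+o(N)$. Hence
$b^k\leq e^{o(N)}b^q\cdot B$. By (\ref{e_trop}) again, some
$\sigma\in\Pc(1,h)$ satisfies
$$\sum_{j=1}^k\psi(\ell_j)\leq\sum_{i\leq m}\psi_{\tau_i}(\sigma_i)+
\sum_{j>m}\psi(\sigma_j).$$
This forces $\sigma$ to be a permutation of $\ell$ and $\sigma_i=\tau_i$ for
$i\leq m$. Thus
$$\lim_{n\to\infty}\frac1n\log(c\cdot f^{n*}\omega^m)=\sum_i\tau_i$$
is a sum of $m$ coordinates of $\ell$.

For $c=\{\omega^q\}$, we find that $\log d_m$ is such a sum. Lemma
\ref{l_trop}, for the class 1 and the vector $(n,\ldots,n,0,\ldots,0)$, shows
that no such sum exceeds $\log d_m$. The vectors $\pm(n,\ldots,n)$ give
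$\sum\ell_j=0$. So for every $m$ the $m$ largest coordinates of $\ell$ add up
to $\log d_m$. Hence the coordinates of $\ell$ are the $\log\mu_j$, and we
conclude using $\mu_1\cdots\mu_k=1$.
\endproof

\section{Uniqueness of Green currents}\label{s_green}

In this section $1\leq q\leq p$, $S$ is a non-zero weakly positive
$\ddc$-closed $(q,q)$-current, and $S_n:=f^n_*S$.

\subsection{Currents with fast decay}

\begin{proposition}\label{p_fast}
Assume that $\lambda(S)>\sqrt{d_{q-1}d_q}$, or that $S$ is closed and
$\lambda(S)>d_{q-1}$. Then $S=\lim f^{n*}\alpha(\{S_n\})$. In particular, $S$
is closed and is determined by its class.
\end{proposition}

The closed case is the theorem of Dinh and Sibony.

\proof
Test forms are finite sums of forms $\Phi=u\Omega$, with $u$ a smooth real
function and $\Omega$ a product of $m$ K\"ahler forms. Fix such a $\Phi$ and
choose $A\geq1$ with $\|f^n_*\Phi\|_{C^1}\lesssim e^{An}$. Put $t:=An$,
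$h:=u\circ f^{-n}\circ\Pi_2$ and $W:=\Pi_1^*S_n\wedge\Pi_2^*f^n_*\Omega$. By
Lemma \ref{l_id},
$$\langle S-f^{n*}\alpha(\{S_n\}),\Phi\rangle=
\int h\,\ddc K_t\wedge W+O(\|S_n\|).$$
The current $W$ is weakly positive and $\ddc$-closed, of mass
$\lesssim\|S_n\|\delta_q(n)$. The forms $\pm\ddc h$ and $dh\wedge d^ch$ are
$\lesssim\Pi_2^*f^n_*\omega$, and $W\wedge\Pi_2^*f^n_*\omega$ has mass
$\lesssim\|S_n\|\delta_{q-1}(n)$. Therefore
$$\Big|\int\ddc h\wedge K_t\wedge W\Big|\lesssim t\|S_n\|\delta_{q-1}(n).$$
If $S$ is closed, an integration by parts ends the proof. In general we use
$\int\ddc(hK_t)\wedge W=0$, which also produces the term
$\int\dbar h\wedge\partial K_t\wedge W$ and its conjugate. By the
Cauchy-Schwarz inequality and Lemma \ref{l_energy}, this term is
$\lesssim\|S_n\|\sqrt{t\,\delta_{q-1}(n)\delta_q(n)}$. Since $d_q>d_{q-1}$, all
these bounds tend to 0.
\endproof

\begin{remark}\label{rk_holder}\rm
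For $a\in V_1$, write $f^*\alpha(f_*a)=\alpha(a)+\ddc w(a)$, with $w(a)$ smooth
and linear in $a$. The terms of the series
$u_a:=\sum_{j\geq0}w(f^j_*a)\circ f^j$ decay exponentially in $C^0$ and grow at
most exponentially in $C^1$. So $u_a$ is H\"older continuous. By Proposition
\ref{p_fast}, the only possible positive closed current in $a$ is
$T_a:=\alpha(a)+\ddc u_a$. It is linear in $a$, it satisfies
$f_*T_a=T_{f_*a}$, and it is positive when $a$ is nef.
\end{remark}

\subsection{Regularization without loss of positivity}

\begin{theorem}\label{th_reg}
If $\lambda(S)>d_{q-1}$, then $S$ is a limit of smooth weakly positive
$\ddc$-closed forms. In particular, $\{S\}$ is nef.
\end{theorem}

The point is that $S$ has no excess intersection with positive closed
currents. The argument is modelled on the theory of densities \cite{DS3}, but
does not use its results. For a positive closed current $\Theta$, restrict
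$S\otimes\Theta$ to $X\times X\setminus\Delta=Z\setminus E$ and denote by
$W(S,\Theta)$ its extension by 0 to $Z$.

\begin{lemma}\label{l_strict}
The current $W:=W(S,\Theta)$ is well defined, weakly positive and
$\ddc$-closed. Its mass is at most $C\|S\|\|\Theta\|$, with $C$ independent of
$S$ and $\Theta$.
\end{lemma}
\proof
By \cite[Theorem 2.4.4]{DS1}, there are smooth positive closed forms
$\Theta_j$, of mass $\lesssim\|\Theta\|$, which converge to a current
$\geq\Theta$. Let $W^+$ be a limit value of
$\Pi_1^*S\wedge\Pi_2^*\Theta_j$. It is weakly positive and $\ddc$-closed, its
mass is $\lesssim\|S\|\|\Theta\|$, and $W^+-W$ is weakly positive. This gives
the mass estimate.

The functions $\kappa_t:=1+\varphi_t/t$ take values in $[0,1]$, vanish near $E$
and tend to 1 outside $E$. For a test form $\Gamma$, we have
$$0=\int\ddc(\kappa_t\Gamma)\wedge W=
\int\kappa_t\,\ddc\Gamma\wedge W+O(t^{-1/2}).$$
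Here we used $\pm\ddc\kappa_t\lesssim\hw_t/t$, the Cauchy-Schwarz inequality,
and Lemma \ref{l_energy} for the product of $W^+$ with a power of $\hw$.
Letting $t\to\infty$ gives $\ddc W=0$.
\endproof

\begin{proposition}\label{p_inter}
Assume $\lambda(S)>d_{q-1}$. If $\Theta$ is a positive closed $(m,m)$-current
and $\Phi$ is a smooth form with $0\leq\Phi\leq\Theta$, then
$\{S\}\cdot\{\Theta\}\geq\langle S,\Phi\rangle$.
\end{proposition}
\proof
Put $W:=W(S,\Theta)$ and $w:=\{E\}\cdot\{W\}$. We have $\gamma_t\geq-C\hw$ on
$U_t$ and $\gamma_t=0$ elsewhere, and the mass of $W$ on $U_t$ tends to 0.
So $\gamma_t\wedge W$ has a limit value $R$ which is weakly positive and
$\ddc$-closed, with class $w$.

\medskip\noindent
{\bf Claim.} {\it For $j\geq1$ and $x\in H^{j,j}(X,\R)$, we have
$w\cdot\Pi_2^*x=0$.}

\medskip
For $j>q$ this holds for reasons of bidegree. Let $1\leq j\leq q$ and assume
the claim for larger indices. Let $F$ be the lift of $f\times f$ to $Z$. As $F$
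preserves $E$, the class of $F^{n*}\hw-\hw$ has the form $\Pi_1^*y+\Pi_2^*y$.
Moreover $\{E\}\cdot\Pi_1^*y=\{E\}\cdot\Pi_2^*y$. By the induction hypothesis,
\begin{align*}
w\cdot\Pi_2^*\omega^j\cdot\hw^{k-1-j}
&=w\cdot\Pi_2^*\omega^j\cdot F^{n*}\hw^{k-1-j}\\
&=\{E\}\cdot\big\{W\big(S_n,f^n_*(\Theta\wedge\omega^j)\big)\big\}
\cdot\hw^{k-1-j}.
\end{align*}
By Lemma \ref{l_strict}, the last number is $O(\|S_n\|\delta_{q-j}(n))$. It
tends to 0 because $d_{q-j}\leq d_{q-1}$. Thus $R\wedge\Pi_2^*\omega^j$ has
zero mass and vanishes. Any real smooth $(j,j)$-form lies between two
multiples of $\omega^j$, so the claim follows.

Let $\eta'$ be the positive multiple of $\hw^{k-1}$ with integral 1 on the
fibers of $E\to\Delta$. By the Leray-Hirsch theorem, the class of $\eta-\eta'$
on $E$ is a sum of terms $\hw^{k-1-j}\cdot\Pi_2^*x_j$ with $j\geq1$. So
$w\cdot\eta=w\cdot\eta'$. Since $q\geq1$, the trace measure of $\Theta$ has no
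atom, and $S\otimes\Theta$ has no mass on $\Delta$. Hence
$$\{S\}\cdot\{\Theta\}=\int\pi^*\alpha_\Delta\wedge W=w\cdot\eta=
\int\gamma_t\wedge\eta'\wedge W.$$
Put $W':=\Pi_1^*S\wedge\Pi_2^*\Phi$. The current $W-W'$ is weakly positive and
has no mass on $E$, so its contribution to the last integral is at least
$-o(1)$ as $t\to\infty$. By Lemma \ref{l_id}, the contribution of $W'$ tends to
$\langle S,\Phi\rangle$.
\endproof

\noindent
{\bf End of the proof of Theorem \ref{th_reg}.} We argue by duality, as in
\cite{HL}. By the Hahn-Banach theorem, it suffices to prove
$\langle S,\Psi\rangle\geq0$ for every real smooth form $\Psi$ which is
non-negative on the smooth weakly positive $\ddc$-closed forms.

View $\Psi$ as a functional on the space of real smooth $\ddc$-closed
$(q,q)$-forms. This space contains $\omega^q$, an interior point of the cone
of weakly positive forms. By the M. Riesz extension theorem, the functional
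extends to a positive current $P$. The current $P-\Psi$ vanishes on closed
forms and on the $(q,q)$-components of exact forms. So it is closed and its
class is 0. Choose $A$ such that $\Phi:=A\omega^m-\Psi$ is positive.
Proposition \ref{p_inter}, applied to $\Theta:=P+\Phi$, gives
$A\|S\|\geq A\|S\|-\langle S,\Psi\rangle$. \hfill$\square$

\subsection{Green currents and equilibrium measure}

\noindent
{\bf Proof of the main theorem, except for the case $q=1$ of part 2.} Since
$\|S_n\|=\{S\}\cdot f^{n*}\omega^m$, Theorems \ref{th_reg} and \ref{th_nef}
give $\lambda(S)=\mu_{i_1}\cdots\mu_{i_q}$. If $i_q>p$, then $\mu_{i_q}\leq1$
and $\lambda(S)\leq d_{q-1}$, which is excluded. This proves part 1. The case
$\lambda(S)>\sqrt{d_{q-1}d_q}$ of part 2 is Proposition \ref{p_fast}.

If $q=p$, part 1 gives $\lambda(S)=d_p$, so the previous case applies. Since
$\mu_p>1\geq\mu_{p+1}$, we have $d_p>\sqrt{d_{p-1}d_{p+1}}$. By Theorem
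\ref{th_simple}, $\{S\}$ lies on the eigenline of $d_p$. Hence $S$ is determined
by its mass and $f^*S=d_pS$. Finally, for each $q\leq p$ there is a non-zero
positive closed $(q,q)$-current $T_q$ with $f^*T_q=d_qT_q$
\cite[Theorem 4.2.1]{DS1}. This proves part 3. \hfill$\square$

\begin{corollary}
If $q\leq p$ and $\mu_q>\mu_{q+1}$, the Green current $T_q$ is unique up to a
constant factor. For every weakly positive $\ddc$-closed $(q,q)$-current $S$,
the sequence $d_q^{-n}f^{n*}S$ converges to a multiple of $T_q$.
\end{corollary}
\proof
By Theorem \ref{th_simple}, the classes of these currents converge to a
multiple of $\{T_q\}$. Apply Proposition \ref{p_fast} to the non-zero limit
values.
\endproof

\begin{corollary}
If one dynamical degree of $f$ is strictly larger than the others, then $f$
has a unique measure of maximal entropy. This measure is mixing and
hyperbolic.
\end{corollary}
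\proof
By Theorem \ref{th_simple}, $d_p$ is simple and is the only eigenvalue of
modulus $d_p$ on $H^{p,p}(X,\R)$. Together with $d_p>d_{p+1}$, this is the
definition of a simple action on cohomology. Under that hypothesis, a mixing
hyperbolic measure of maximal entropy is constructed in
\cite[Theorem 4.4.2]{DS1}, and its uniqueness is proved in \cite{dTD}.
\endproof

For the same reason, exponential mixing of all orders \cite{BD} and the
equidistribution of saddle periodic points \cite{LZ} hold for all these maps.

\begin{remark}\label{rk_sharp}\rm
The map $f\times{\rm id}$ on $X\times\mathbb{P}^1$ has the same integer $p$ and
the same degrees $d_0,\ldots,d_p$ as $f$. For $q\leq p$, the currents
$T_{q-1}\otimes[z]$ with $z\in\mathbb{P}^1$ are distinct and cohomologous, and
they satisfy $\lambda=d_{q-1}$. So the eigenvalue $d_{q-1}$ cannot be allowed
in $V_q$.
\end{remark}

\section{Currents of bidegree $(1,1)$}\label{s_11}

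\subsection{Reduction to a form of bidegree $(0,2)$}

By Proposition \ref{p_fast}, the following result completes the proof of the
main theorem.

\begin{theorem}\label{th_11}
A positive $\ddc$-closed $(1,1)$-current $S$ with class in $V_1$ is closed.
\end{theorem}

Let $\Fc$ be the cone of nef classes in $V_1$ and $\Fc^\circ$ its relative
interior. Both are invariant, and any $a,a'\in\Fc^\circ$ satisfy $a\leq Ca'$
for some $C$. So the largest integer $\nu$ with $a^\nu\neq0$ is the same for
all $a\in\Fc^\circ$, and any product of $\nu+1$ classes of $\Fc$ vanishes. We
have $\nu<k$, because $a^k$ is invariant under $f_*$. Put
$P(a):=a^\nu\cdot\omega^{k-\nu}>0$.

By Theorem \ref{th_reg}, the classes $\{S_n\}$ belong to $\Fc$. They tend to 0,
so we can fix $c\in\Fc^\circ$ with $\{S_n\}\leq c$ for all $n\geq0$. The energy
inequality below is of the type introduced by Forn\ae ss and Sibony \cite{FS}.

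\begin{lemma}\label{l_beta}
We have $S_n\leq kT_c$ for $n\geq0$. Moreover, there is a $\dbar$-exact $L^2$
form $\beta$ of bidegree $(0,2)$ such that $\partial\beta=-\dbar S$ and such
that the forms $\beta_n:=f^n_*\beta$, $n\geq 0$, satisfy
\begin{equation}\label{e_beta}
\int\beta_n\wedge\overline\beta_n\wedge\Omega\leq c^2\cdot\Omega
\end{equation}
for all smooth positive closed $(k-2,k-2)$-forms $\Omega$.
\end{lemma}
\proof
Let $G_j$ be smooth strictly positive $\ddc$-closed forms converging to $S$.
Apply Proposition \ref{p_rkt} to $f^n_*G_j$, to a strictly positive test form
$\Phi$ and to $b=c+\epsilon\{\omega\}$. As $\{S_n\}\cdot b^{k-1}\leq b^k$, we
get K\"ahler forms $\theta_{j,\epsilon}$ in $b$ with
$\langle f^n_*G_j,\Phi\rangle\leq(k+o(1))\langle\theta_{j,\epsilon},\Phi\rangle$
as $j\to\infty$. Let $j\to\infty$ and then $\epsilon\to0$. The limit values of
$\theta_{j,\epsilon}$ are positive closed currents in $c$, hence equal to
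$T_c$. This proves the first assertion.

By the $\ddc$-lemma, $\dbar G_j=-\partial\dbar\sigma_j$ for a smooth
$(0,1)$-form $\sigma_j$. The form
$G_j+\dbar\sigma_j+\partial\overline\sigma_j$ is closed and its class is
$\{G_j\}$. Therefore
$$\{G_j\}^2\cdot\Omega=\int\big(G_j^2+
2\,\dbar\sigma_j\wedge\partial\overline\sigma_j\big)\wedge\Omega,$$
and both terms on the right are non-negative. Taking $\Omega=\omega^{k-2}$, we
see that $\dbar\sigma_j$ is bounded in $L^2$. Let $\beta$ be a weak limit
value. The same identity for $f^{n*}\Omega$ and lower semi-continuity give
(\ref{e_beta}).
\endproof

We have to prove that $\beta=0$. If $\nu\leq1$, this follows from
(\ref{e_beta}). So we assume from now on that $\nu\geq2$.

\subsection{Transfer of test forms}

Let $\Psi$ be a smooth form of bidegree $(k,k-j)$, with $j=1$ or 2. For a
K\"ahler form $\theta$, let $[\Psi]_\theta$ be the density
$\sup|\xi\wedge\Psi|$, where $\xi$ runs over the $(0,j)$-covectors with
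$|\xi|_\theta\leq1$. For $a\in\Fc^\circ$, define the {\it size} $|\Psi|_a$ by
$$|\Psi|_a^2:=\inf_\rho\ \limsup_{\{\theta\}\to a}\int\frac{[\Psi]_\theta^2}{\rho},$$
where $\rho$ runs over the smooth volume forms of mass 1. The size is finite,
non-decreasing in $a$ and homogeneous of degree $j/2$ in $a$. It satisfies
$|f^*\Psi|_{f^*a}=|\Psi|_a$.

We will bound sizes in the following way. Let $\varrho\geq0$ be a smooth form
of maximal degree and $\Theta$ a smooth positive closed form. Then
\begin{equation}\label{e_size}
[\Psi]_\theta^2\leq\varrho\,(\theta^j\wedge\Theta)\mbox{ for all }\theta
\quad\Longrightarrow\quad|\Psi|_a^2\leq(a^j\cdot\Theta)\int\varrho.
\end{equation}

The next proposition replaces an arbitrary test form by one which is divisible
by a prescribed closed form.

\begin{proposition}\label{p_transfer}
Let $n\geq0$ and $a=a_1+\cdots+a_r$ with $a_i\in\Fc^\circ$. Let $\Psi$ be a
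smooth $(k,k-2)$-form with $|\Psi|_a<A$ and $|\dbar\Psi|_a<B$. For small
$\epsilon>0$, there are K\"ahler forms $\theta,\theta_1,\ldots,\theta_r$, whose
classes tend to $a,a_1,\ldots,a_r$ as $\epsilon\to0$, and a smooth $(2,0)$-form
$\Gamma$ with the following properties. If
$$\Omega:=P(a)^{-1}(\theta_1+\cdots+\theta_r)^{\nu-2}\wedge\omega^{k-\nu},$$
then $\langle\beta_n,\Gamma\wedge\Omega\rangle\to\langle\beta_n,\Psi\rangle$ as
$\epsilon\to0$, and
$$\int|\Gamma|_\theta^2\,\theta^2\wedge\Omega\leq C_kA^2,\qquad
\int|\dbar\Gamma|_\theta^2\,\theta^2\wedge\Omega\leq C_kB^2.$$
\end{proposition}
\proof
{\bf Step 1: a collapsing metric.} Averaging two volume forms, we find $\rho$
such that $\int[\Psi]_\theta^2/\rho\leq2A^2$ and
$\int[\dbar\Psi]_\theta^2/\rho\leq2B^2$ whenever $\{\theta\}$ is close to $a$.
By Richberg's theorem \cite{Richberg}, there are K\"ahler forms
$\theta_i=T_{a_i}+\epsilon^2\omega+\ddc w_i$ with $|w_i|\leq\epsilon$. Put
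$T:=\sum\theta_i$, $\theta_0:=T+\epsilon\omega$ and
$$\Vc:=\int\theta_0^k=\binom k\nu\epsilon^{k-\nu}(P(a)+o(1)).$$
Let $\theta_0+\ddc u$ be the K\"ahler form such that
$(\theta_0+\ddc u)^k=\Vc\rho$, with $\min u=0$.

We show that $\max u\to0$ as $\epsilon\to0$. Fix $l\geq1$ and put
$s_l:=\|f^l_*a\|$. By Remark \ref{rk_holder}, for small $\epsilon$ we can write
$f^l_*\theta_0=\alpha+\ddc w$ with $\alpha\leq Cs_l\omega$ and $|w|\leq Cs_l$,
where $C$ does not depend on $l$. Let $\psi$ be $\theta_0$-p.s.h. with
$\sup\psi=0$. The exponential estimate for $\omega$-p.s.h. functions gives
$\int e^{-\kappa\psi/s_l}f^{l*}\omega^k\leq C'$, with $\kappa>0$ and $C'\geq1$
independent of $l$. We also have $\rho\leq C_\rho^lf^{l*}\omega^k$. By Jensen's
inequality,
$$\int e^{-\kappa\psi/(ls_l)}\rho\leq C'C_\rho.$$
Theorem \ref{th_dgg}, applied to $\theta_0/(ls_l)$, shows that
$\max u\lesssim ls_l$ for small $\epsilon$. Since $ls_l\to0$, we can choose
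positive numbers $\varkappa\geq\max u$ which tend to 0 with $\epsilon$.

Set $v:=u/4+u^2/(8\varkappa)$ and $\theta:=\theta_0+\ddc v$. With
$\tau:=1/4+u/(4\varkappa)\in[1/4,1/2]$, we have
$$\theta=(1-\tau)\theta_0+\tau(\theta_0+\ddc u)+(4\varkappa)^{-1}du\wedge d^cu.$$
Hence
\begin{equation}\label{e_theta}
\theta\geq\theta_0/2,\qquad\theta^k\geq4^{-k}\Vc\rho,\qquad
dv\wedge d^cv\leq\varkappa\theta.
\end{equation}

\noindent
{\bf Step 2: Hodge projection.} Let $\|\cdot\|_2$ be the $L^2$ norm for the
metric $\theta$ and the probability measure $\theta^k/\Vc$. By
(\ref{e_beta}), $\|\beta_n\|_2$ stays bounded as $\epsilon\to0$. Write
$\Psi=\Vc^{-1}\Gamma_0\wedge\theta^{k-2}$ with $\Gamma_0$ of bidegree $(2,0)$.
Up to a dimensional constant, pairing a $(0,2)$-form with $\Psi$ amounts to
taking its scalar product with $\overline\Gamma_0$. The choice of $\rho$ and
(\ref{e_theta}) therefore give $\|\overline\Gamma_0\|_2\lesssim A$ and
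$\|\dbar^*\overline\Gamma_0\|_2\lesssim B$.

Let $\overline\Gamma$ be the orthogonal projection of $\overline\Gamma_0$ on
$\ker\dbar$. It is smooth, and
$\dbar^*\overline\Gamma=\dbar^*\overline\Gamma_0$. We have
$\partial^*\overline\Gamma=0$ for reasons of bidegree. So the equality of the
$\partial$- and $\dbar$-Laplacians yields
$$\|\Gamma\|_2\lesssim A\qquad\mbox{and}\qquad
\|\dbar\Gamma\|_2=\|\partial\overline\Gamma\|_2=
\|\dbar^*\overline\Gamma\|_2\lesssim B,$$
with dimensional constants. As $\dbar\beta_n=0$, we also have
$\langle\beta_n,\Psi\rangle=\Vc^{-1}\int\beta_n\wedge\Gamma\wedge\theta^{k-2}$.

\medskip\noindent
{\bf Step 3: removal of the negligible terms.} Write
$\theta^{k-2}-\theta_0^{k-2}=\ddc v\wedge\Xi$, where $\Xi$ is closed and
$0\leq\Xi\lesssim\theta^{k-3}$. Integrating by parts with respect to $\dbar$
only, we get
$$\Big|\int\beta_n\wedge\Gamma\wedge\ddc v\wedge\Xi\Big|=
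\frac1\pi\Big|\int\beta_n\wedge\dbar\Gamma\wedge\partial v\wedge\Xi\Big|
\lesssim\Vc\sqrt\varkappa\,\|\beta_n\|_2B=o(\Vc).$$
Next, $\theta_0^{k-2}$ is a combination of the forms
$\Omega_j:=T^j\wedge(\epsilon\omega)^{k-2-j}\lesssim\theta^{k-2}$. Since
$\{T\}=a+r\epsilon^2\{\omega\}$ and $c^2\cdot a^{\nu-1}=0$, we have
$c^2\cdot\Omega_j=O(\epsilon^{k-\nu+1})$ for $j\neq\nu-2$. For these $j$, the
Cauchy-Schwarz inequality and (\ref{e_beta}) give
$\int\beta_n\wedge\Gamma\wedge\Omega_j=o(\Vc)$.

The remaining term $\Vc^{-1}\binom{k-2}{\nu-2}\Omega_{\nu-2}$ is the product of
$\Omega$ by a number which tends to $\binom{k-2}{\nu-2}/\binom k\nu$. We absorb
this number into $\Gamma$. The two integral bounds follow from
$\theta^2\wedge\Omega\lesssim\theta^k/\Vc$.
\endproof

Let $\Omega'$ be a smooth closed form with $0\leq\Omega'\leq\Omega$. In local
$\theta$-orthonormal coframes, $\dbar\Gamma$ is a sum of terms
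\begin{equation}\label{e_frame}
g\,\xi\wedge\xi'\wedge\overline{\xi''},\qquad
|g|\lesssim|\dbar\Gamma|_\theta,
\end{equation}
with $\xi,\xi',\xi''$ unit $(1,0)$-forms. For any K\"ahler form $\theta'$, the
Cauchy-Schwarz inequality gives
\begin{align*}
[\Gamma\wedge\Omega']_{\theta'}^2&\lesssim
\big(|\Gamma|_\theta^2\,\theta^2\wedge\Omega\big)
\big(\theta'^2\wedge\Omega'\big),\\
[\dbar\Gamma\wedge\Omega']_{\theta'}^2&\lesssim
\big(|\dbar\Gamma|_\theta^2\,\theta^2\wedge\Omega\big)
\big(\theta'\wedge\theta\wedge\Omega'\big).
\end{align*}
By (\ref{e_size}), for all $a'\in\Fc^\circ$ and with dimensional constants,
\begin{equation}\label{e_pieces}
|\Gamma\wedge\Omega'|_{a'}^2\lesssim A^2\,(a'^2\cdot\Omega'),\qquad
|\dbar(\Gamma\wedge\Omega')|_{a'}^2\lesssim B^2\,(a'\cdot\theta\cdot\Omega').
\end{equation}

\subsection{Interpolation norms}

For $0\leq s\leq1$ and $a\in\Fc^\circ$, define
$$\Nc^a_s(n):=\sup\frac{|\langle\beta_n,\Psi\rangle|}{A^{1-s}B^s},$$
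where the supremum is over all $\Psi,A,B$ with $|\Psi|_a<A$ and
$|\dbar\Psi|_a<B$. We have $\Nc_s^a(n+1)=\Nc_s^{f^*a}(n)$. Changing $a$
multiplies these numbers by factors bounded above and below independently of
$n$. Moreover $\Nc^c_0(n)\lesssim1$. Indeed, given $\rho$, choose $\theta$ in
$c+\epsilon\{\omega\}$ with $\theta^k$ proportional to $\rho$. Then
$\int|\beta_n|_\theta^2\,\rho\lesssim1$ by (\ref{e_beta}), and the
Cauchy-Schwarz inequality applies.

\begin{lemma}\label{l_gap}
There is $\kappa>0$ such that, uniformly for $n\geq0$, $t\geq1$ and
$0\leq s\leq s'\leq1$,
$$\Nc^c_{s'}(n)\lesssim\sqrt t\,\Nc^c_s(n)+e^{-\kappa t}.$$
\end{lemma}
\proof
Let $|\Psi|_c<A$ and $|\dbar\Psi|_c<B$. If $A\leq B$, then
$A^{1-s}B^s\leq A^{1-s'}B^{s'}$ and there is nothing to prove. Otherwise
$B\leq A^{1-s'}B^{s'}$, and it suffices to show that
$$|\langle\beta_n,\Psi\rangle|\lesssim
\big(\sqrt t\,\Nc^c_s(n)+e^{-\kappa t}\big)B.$$
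By Proposition \ref{p_transfer} with $a=c$ and $r=1$, we may assume that
$\Psi=\Gamma\wedge\Omega$. The form
$\varrho:=|\dbar\Gamma|_\theta^2\,\theta^2\wedge\Omega$ has mass $\lesssim B^2$,
and $\Theta:=\theta\wedge\Omega$ has bounded mass. Put
$$\Psi_t:=-\frac i\pi\Pi_{1*}(\partial K_t\wedge\Pi_2^*\dbar\Psi).$$
The form $\Lc_t\Psi-\Psi_t$ is $\dbar$-closed, because
$\gamma_t\wedge\eta=\pi^*\alpha_\Delta+\ddc K_t$. So
$\dbar\Psi_t=\Lc_t\dbar\Psi$. Since $\beta_n$ is $\dbar$-exact, Lemma
\ref{l_id} also gives
$\langle\beta_n,\Psi_t\rangle=\langle\beta_n,\Lc_t\Psi\rangle\to
\langle\beta_n,\Psi\rangle$ as $t\to\infty$.

We apply the Cauchy-Schwarz inequality on the fibers of $\Pi_1$, separating
$g\,\xi\wedge\xi'$ from $\overline{\xi''}$ in (\ref{e_frame}). For any K\"ahler
form $\theta'$, this gives
\begin{align*}
[\Psi_t]_{\theta'}^2&\lesssim
\Pi_{1*}\big((d\varphi_t\wedge d^c\varphi_t+\hw)\wedge\hw^{k-1}\wedge
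\Pi_2^*\varrho\big)\,
\Big(\theta'^2\wedge\Pi_{1*}\big(\hw^{k-1}\wedge\Pi_2^*\Theta\big)\Big),\\
[\dbar\Psi_t]_{\theta'}^2&\lesssim
\Pi_{1*}\big(\hw_t\wedge\hw^{k-1}\wedge\Pi_2^*\varrho\big)\,
\Big(\theta'\wedge\Pi_{1*}\big(\hw_t\wedge\hw^{k-1}\wedge
\Pi_2^*\Theta\big)\Big).
\end{align*}
By Lemma \ref{l_energy} and (\ref{e_size}), we have
$|\Psi_t|_c\lesssim\sqrt tB$ and $|\dbar\Psi_t|_c\lesssim B$. Hence
$|\langle\beta_n,\Psi_t\rangle|\lesssim\sqrt t\,\Nc_s^c(n)B$.

It remains to prove that
$|\langle\beta_n,\Psi_{t+1}-\Psi_t\rangle|\lesssim e^{-\kappa t}B$ and to sum
these bounds. Put $h:=\varphi_{t+1}-\varphi_t$. We have
$\partial\beta_n=-\dbar S_n$, and $\dbar\Psi$ is closed. After two integrations
by parts, the quantity to be bounded becomes
$$\frac1\pi\Big|\int\dbar h\wedge\eta\wedge\Pi_1^*S_n\wedge
\Pi_2^*(\dbar\Gamma\wedge\Omega)\Big|.$$
By (\ref{e_frame}) and the Cauchy-Schwarz inequality, its square is at most a
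constant times
$$\int dh\wedge d^ch\wedge\hw^{k-1}\wedge\Pi_1^*S_n\wedge\Pi_2^*\Theta\ \times
\int_{U_t}\hw^{k-1}\wedge\Pi_1^*S_n\wedge\Pi_2^*\varrho.$$
The first integral is bounded, by Lemma \ref{l_energy}. On the fiber of
$\Pi_2$ over a point $y$, we have $\hw\lesssim{\rm dist}(\cdot,y)^{-2}\omega$
outside $E$. By Fubini's theorem and Lemma \ref{l_beta}, the second integral is
at most a constant times
$$B^2\sup_y\int_{{\rm dist}(\cdot,y)\leq Ce^{-t}}
{\rm dist}(\cdot,y)^{2-2k}\,T_c\wedge\omega^{k-1}.$$
The potentials of $T_c$ are H\"older continuous, with some exponent $2\kappa$.
So $T_c$ has mass $\lesssim R^{2k-2+2\kappa}$ on balls of radius $R$, and the
last expression is $\lesssim e^{-2\kappa t}B^2$.
\endproof

Assume now that $\beta\neq0$. Then $\Nc_s^a(n)$ is positive, and it is finite
by Lemma \ref{l_gap}. Its logarithm has bounded increments in $n$. So
$$r(s):=\liminf_{n\to\infty}-\frac1n\log\Nc_s^a(n)$$
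is a real number, independent of $a$. Lemma \ref{l_gap} with $t=n^2$ shows
that $r(s)$ is {\it non-decreasing} in $s$. The set $\Lambda:=\Lambda(c)$ is
finite, and its elements are positive because $c\in V_1$.

\begin{lemma}\label{l_rate}
For each $s\in[0,1]$, there are $\ell\geq\ell'$ in $\Lambda$ such that $r(s)$
belongs to
$$I(\ell,\ell'):=\Big[\frac{\ell+\ell'-s\ell}2,\
\frac{\ell+\ell'-s\ell'}2\Big].$$
\end{lemma}
\proof
We use the construction of Section \ref{s_growth}, with $h$ replaced by $c$
and with the nef class $\{\omega^{k-\nu}\}$. Let $\tau\in\Lambda^\nu$ be the
selected element, and put $a_u:=c(u,N)$ and $a:=\sum_{u\in\Lambda}a_u$. There
is $\eta_0>0$ such that, for $\sigma\in\Pc(\omega^{k-\nu},c)$ and
$u\in\Lambda^\nu$,
$$\sum\psi_{u_i}(\sigma_i)\leq\sum\psi(\tau_i)-\eta_0,$$
unless $\sigma=u$ and this vector is a permutation of $\tau$. Fix
$0<\epsilon_0<1$ with $4\epsilon_0\max\Lambda<\eta_0$ and put
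$M:=\lfloor\epsilon_0N\rfloor$.

Consider a monomial $\Xi=a_{u_3}\cdots a_{u_\nu}$. If $(u_3,\ldots,u_\nu)$ can
be completed to a permutation of $\tau$, let $\ell\geq\ell'$ be the two missing
entries. Otherwise choose $\ell\geq\ell'$ arbitrarily in $\Lambda$. For
$|i|,|j|\leq M$, formula (\ref{e_trop}) gives
\begin{equation}\label{e_split}
P(a)^{-1}\big(f^{i*}a\cdot f^{j*}a\cdot\Xi\cdot\omega^{k-\nu}\big)\leq
N^{O(1)}e^{\max(i\ell+j\ell',\,i\ell'+j\ell)}.
\end{equation}

Let $n\geq M$, $|\Psi|_a<A$ and $|\dbar\Psi|_a<B$. Apply Proposition
\ref{p_transfer} to the decomposition $a=\sum a_u$. The form $\Omega$ is a sum
of at most $|\Lambda|^k$ monomials $\Omega'$. Each of them corresponds to a
monomial $\Xi$, hence to a pair $(\ell,\ell')$. Put
$\Psi':=\Gamma\wedge\Omega'$ and $a^\pm:=f^{\pm M*}a$. By (\ref{e_pieces}) and
(\ref{e_split}), for small $\epsilon$ and up to factors $N^{O(1)}$, we have
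$$|\Psi'|_{a^\pm}\leq Ae^{\pm M(\ell+\ell')/2},\qquad
|\dbar\Psi'|_{a^+}\leq Be^{M\ell/2},\qquad
|\dbar\Psi'|_{a^-}\leq Be^{-M\ell'/2}.$$
We estimate $\langle\beta_n,\Psi'\rangle$ using either $a^+$ or $a^-$, sum over
the monomials and let $\epsilon\to0$. Writing $I(\ell,\ell')=[r^-,r^+]$, we
obtain, uniformly in $n\geq M$,
\begin{equation}\label{e_step}
\Nc_s^a(n)\leq N^{O(1)}\max_{\ell\geq\ell'}\ \min\big(
e^{Mr^+}\Nc_s^a(n+M),\ e^{-Mr^-}\Nc_s^a(n-M)\big).
\end{equation}

Suppose that $r(s)$ is at distance larger than $2\delta>0$ from all the
intervals $I(\ell,\ell')$. Fix $N$ so large that the factor $N^{O(1)}$ in
(\ref{e_step}) is at most $e^{\delta M}$. For $j\geq1$, put
$$D_j:=\frac1M\log\frac{\Nc_s^a((j-1)M)}{\Nc_s^a(jM)}.$$
The lower limit of the Ces\`aro means of $(D_j)$ is $r(s)$. So
$D_j\leq r(s)+\delta$ for some $j$. By (\ref{e_step}) with $n=jM$, one of the
intervals satisfies $D_j\geq r^--\delta$ and $D_{j+1}\leq r^++\delta$. Since
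$r^-\leq r(s)+2\delta$, this interval lies below $r(s)-2\delta$. Hence
$D_{j+1}\leq r(s)-\delta$. By induction, the same bound holds for all later
terms. This contradicts the value of the lower limit.
\endproof

\noindent
{\bf End of the proof of Theorem \ref{th_11}.} Suppose that $\beta\neq0$. Since
$\Lambda$ is finite, the same pair $(\ell,\ell')$ works in Lemma \ref{l_rate}
along a sequence of positive numbers $s$ decreasing to 0. Along this sequence,
$r(s)$ tends to $(\ell+\ell')/2$. As $r$ is non-decreasing, we get
$r(s)\geq(\ell+\ell')/2$ for all $s>0$. But Lemma \ref{l_rate} gives
$r(s)\leq(\ell+\ell'-s\ell')/2$ along the sequence, and $\ell'>0$. This is a
contradiction. So $\beta=0$, hence $\dbar S=0$ and the real current $S$ is
closed. \hfill$\square$

\end{document}
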